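\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\TT}{\mathsf T}
\newcommand{\Mbar}[1]{\overline{\mathcal M}_{#1}}
\newcommand{\F}[1]{\mathcal F_{#1}}
\newcommand{\Kbar}{\overline{\mathcal K}}
\newcommand{\Dbar}{\overline D}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\irr}{\mathrm{irr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sh}{Sh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
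\newtheorem{corollary}[theorem]{Corollary}

\title{$\Mbar{10,10}$ is birational to a modular Calabi--Yau variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\Mbar{10,10}$ has a minimal model with trivial canonical bundle, simply connected smooth locus and holonomy $\mathrm{SU}(37)$. Its canonical form lies in a rank four summand of $H^{37}(\Mbar{10,10})$, which we identify with the spinor Galois representation of Kurokawa's Siegel cusp form of weight $20$. All symmetric quotients of $\Mbar{10,10}$ and $\F{11,9}$ are birational to irreducible Calabi--Yau varieties as well.
\end{abstract}

\maketitle

\section*{Introduction}

Moduli spaces of pointed curves that are neither uniruled nor of general type are rare. The classical example is $\Mbar{1,11}$. It has Kodaira dimension zero, its canonical form is given by Ramanujan's cusp form $\Delta$, and its middle cohomology is the motive of $\Delta$; see \cite{CF,PR}.

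In higher genus, Farkas and Verra \cite{FV} found that the universal Jacobian $\Mbar{10,10}/S_{10}$ has Kodaira dimension zero; see also \cite{BFV}. Barros and Mullane \cite{BM} then proved the same for $\Mbar{10,10}$. This is a statement about plurigenera. It does not provide a model with trivial canonical class, since the existence of good minimal models in Kodaira dimension zero is a case of the abundance problem. Nor does it say which of the building blocks of such a model (abelian, symplectic or Calabi--Yau) occur. Our main result settles both points.

Following \cite{GKP,GGK}, a normal projective variety $X$ with canonical singularities and $\omega_X\cong\OO_X$ is an \emph{irreducible Calabi--Yau variety} if $H^0(X'_\reg,\Omega^p)=0$ for $0<p<\dim X$ and for every finite cover $X'\to X$ that is \'etale in codimension one. Such covers are called quasi-\'etale.

\begin{theorem}\label{thm1}
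The moduli space $\Mbar{10,10}$ is birational to a projective variety $X$ of dimension $37$, with $\qq$-factorial terminal singularities, such that:
\begin{enumerate}
\item $\omega_X\cong\OO_X$, and $\Cl(X)$ is freely generated by $\psi_1,\ldots,\psi_{10}$;
\item the smooth locus $X_\reg$ is simply connected;
\item $X$ is an irreducible Calabi--Yau variety. Its singular Ricci-flat metrics have holonomy $\mathrm{SU}(37)$.
\end{enumerate}
\end{theorem}

One may next ask what replaces $\Delta$ in genus ten. The space of Siegel cusp forms of weight $20$ for $\mathrm{Sp}_4(\zz)$ has dimension three. It is spanned by two Saito--Kurokawa lifts and an eigenform $\Upsilon$ with rational eigenvalues, found by Kurokawa \cite{Ku}. This is the first cusp form for $\mathrm{Sp}_4(\zz)$ that is not a lift. Let $\rho_{\Upsilon,\ell}$ be the four-dimensional $\ell$-adic Galois representation whose $L$-function is the spinor $L$-function of $\Upsilon$, cf.\ \cite{We}.

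\begin{theorem}\label{thm2}
The Hodge structure $H^{37}(\Mbar{10,10},\qq)$ has a direct summand $\TT$ of rank four and Hodge types
$$(37,0),\quad(19,18),\quad(18,19),\quad(0,37),$$
whose complexification contains the line $H^{37,0}(\Mbar{10,10})$. For every prime $\ell$, the subspace $\TT\otimes\overline\qq_\ell$ is stable under $\mathrm{Gal}(\overline\qq/\qq)$, and its semisimplification is $\rho_{\Upsilon,\ell}$.
\end{theorem}

Theorem \ref{thm2} uses Arthur's endoscopic classification \cite{A2}, whose last outstanding inputs are the subject of the recent preprints \cite{AGIKMS,HD}. Only \S\ref{motive} and Corollary \ref{borcherds} depend on this classification.

Let $\F{g,n}$ be the moduli space of $n$-pointed polarized $K3$ surfaces of genus $g$. In \cite{BM} it is also shown that the quotients of $\Mbar{10,10}$ by subgroups of $S_{10}$, and of $\F{11,9}$ by subgroups of $S_8$, have Kodaira dimension zero. We strengthen this as follows.

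\begin{theorem}\label{thm3}
For all subgroups $G\leq S_{10}$ and $H\leq S_9$, the spaces $\Mbar{10,10}/G$ and $\F{11,9}/H$ are birational to irreducible Calabi--Yau varieties with terminal singularities, whose smooth loci have finite fundamental group.
\end{theorem}

We start from the pencils of nodal curves on $K3$ surfaces introduced in \cite{FV}, and from the way two such pencils are played against each other in \cite{BM}. They show that the \emph{numerical} dimension of $\Mbar{10,10}$ is zero, which produces $X$. The main new geometric step is the computation of $\pi_1(X_\reg)$. For this we map an open part of the $K3$ surface itself to $X$ and apply a theorem of Nori. The decomposition theorem then splits $X$ as a product. The group $S_{10}$ permutes the factors transitively, and there is only one because $37$ is prime.

For Theorem \ref{thm2} we use Ma's identification \cite{Ma} of canonical forms on $\F{11,9}$ with cusp forms of weight $28$ on $\mathrm O(2,19)$. We construct such a form from $\Upsilon$ by the multiplicity formula. As the geometric genus is one, it has to be the canonical form.

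Sections \ref{prelim} and \ref{pencils} collect the divisors and curves we need. In Section \ref{minimal} we construct $X$, and in Section \ref{fundamental} we compute the fundamental group of its smooth locus. Theorems \ref{thm1} and \ref{thm3} are proved in Section \ref{irreducible}, and Theorem \ref{thm2} in Section \ref{motive}. Section \ref{further} contains applications to holomorphic tensors and to a Borcherds product. We do not decide whether $X$ can be chosen smooth.

\section{Preliminaries}\label{prelim}

We work over $\cc$, except for the Galois representations in \S\ref{motive}. We regard $\Mbar{g,n}$ as a stack, and birational statements refer to its coarse space. Let $\pi:\Mbar{10,10}\to\Mbar{10}$ be the forgetful map. For $0\le i\le5$ and $I\subset\{1,\ldots,10\}$, the divisor $\Delta_{i:I}$, of class $\delta_{i:I}$, parametrizes curves with a separating node having genus $i$ and the markings $I$ on one side. By \cite{AC}, the integral Picard group of $\Mbar{10,10}$ is freely generated by $\lambda$, the $\psi_j$, $\delta_\irr$ and the $\delta_{i:I}$. The canonical class of the stack is
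$$K=13\lambda+\sum\psi_j-2\delta_\irr-2\sum\delta_{i:I}.$$

Let $\Dbar\subset\Mbar{10,10}$ be the closure of the locus where $h^0(C,\OO_C(x_1+\ldots+x_{10}))\geq2$. Let $\Kbar\subset\Mbar{10}$ be the closure of the locus of curves on $K3$ surfaces. Both are irreducible divisors. By \cite[Thm.~5.4]{L} and \cite[Thm.~1.6]{FP},
\begin{equation}\label{classes}
\Dbar=-\lambda+\sum\psi_j-\sum\binom{||I|-i|+1}{2}\delta_{i:I},
\qquad
\Kbar=7\lambda-\delta_\irr-\sum_{i=1}^5b_i\delta_i,
\end{equation}
with all $b_i\geq5$. Hence there is a holomorphic $37$-form $\Omega$ on $\Mbar{10,10}$ with divisor
\begin{equation}\label{Z}
Z=\Dbar+2\pi^*\Kbar+\sum c_{i:I}\Delta_{i:I},
\qquad c_{0:I}\geq1,\quad c_{i:I}\geq8\ \text{ for } i\geq1.
\end{equation}
This decomposition is the one used in \cite{FV,BM}; for the corresponding form on the universal Jacobian see also \cite[Prop.~3.1]{CH}. The coarse space has quotient singularities, so $\Omega$ is holomorphic on every smooth projective model. We set
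$$\UU=\Mbar{10,10}\setminus\operatorname{Supp}Z .$$

The link with $K3$ surfaces is the following result of Barros.

\begin{theorem}[{\cite[Thm.~0.4]{B}}]\label{barros}
There is a birational map $\Mbar{10,10}/S_2\dashrightarrow\F{11,9}$. It sends a general $[C,a+b,y_1,\ldots,y_8]$ to the unique $(S,H,y_0,y_1,\ldots,y_8)$ such that $C/(a\sim b)$ is a member of $|H|$ with its node at $y_0$.
\end{theorem}

We also need two general results. For an effective divisor $D$ on a smooth projective variety, let $D=P_\sigma(D)+N_\sigma(D)$ be the divisorial Zariski decomposition \cite[Ch.~III]{Na}. One has $0\leq P_\sigma(D)\leq D$, and the class of $P_\sigma(D)$ is a limit of movable classes. The numerical dimension $\kappa_\sigma(D)$ is zero exactly when $P_\sigma(D)=0$.

\begin{theorem}[\cite{D,G}]\label{mmp}
If $Y$ is smooth and projective with $\kappa_\sigma(K_Y)=0$, then $Y$ has a $\qq$-factorial terminal minimal model $X$. The birational contraction $Y\dashrightarrow X$ contracts exactly the components of $N_\sigma(K_Y)$.
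\end{theorem}

\begin{theorem}[{\cite[Thm.~1.5]{HP}}]\label{BB}
A projective variety with canonical singularities and numerically trivial canonical class has a quasi-\'etale cover of the form $A\times X_1\times\ldots\times X_k$. Here $A$ is an abelian variety, and each $X_i$ is an irreducible Calabi--Yau or irreducible symplectic variety of dimension at least two.
\end{theorem}

The factors $X_i$ have no reflexive $1$-forms, and their tangent sheaves are stable \cite[Prop.~8.20]{GKP}.

\section{Lefschetz pencils on $K3$ surfaces of genus $11$ and $10$}\label{pencils}

Let $(S,H,y_0)\in\F{11,1}$ be very general, and let $\epsilon:\tilde S\to S$ be the blow-up at $y_0$, with exceptional curve $e$. Since $\Pic S=\zz H$ and $H^2=20$, subschemes of length five impose independent conditions on $|H|$ by \cite[Thm.~1.1]{Kn}. It follows that $|\epsilon^*H-2e|$ embeds $\tilde S$ in $\pp^8$ as a surface of degree $16$, on which $e$ is a conic. A hyperplane section $C\not\supset e$ has arithmetic genus $10$. If $C\cdot e=a+b$, the hyperplanes cut out on $C$ the complete linear system $|\omega_C(-a-b)|$.

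Let $P$ be the pencil of hyperplane sections through seven general points $y_1,\ldots,y_7$. It is a general pencil, so it has $16$ distinct base points $y_1,\ldots,y_{16}\notin e$. Its members are irreducible with at most one node, and the nodes are not on $e$. Exactly two members $C_1,C_2$ are tangent to $e$, and they are smooth. By Theorem \ref{barros}, for general $C\in P$ the curve $(C,a,b,y_1,\ldots,y_7)$ is general in $\Mbar{10,9}$. Moreover $y_8,\ldots,y_{16}$ are exactly the points that complete it to a point of $\Dbar$.

The total space of $P$ is a $K3$ surface blown up $17$ times. Thus $P\cdot\lambda=2+9=11$ and $P\cdot\delta_\irr=41+36=77$, which gives $P\cdot\Kbar=0$. Since the general member is not in $\Kbar$,
\begin{equation}\label{disjoint}
\text{no member of $P$ lies in }\Kbar.
\end{equation}

The next lemma is due to \cite{FV} and \cite{BM}. We recall the computation.

\begin{lemma}\label{curves}
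There are covering curves $\Gamma$ of $\Dbar$ and $\Theta$ of $\Delta_{0:\{1,2\}}$ with
$$\Gamma\cdot\Dbar=-2,\qquad\Gamma\cdot\delta_{0:\{1,2\}}=2,\qquad\Theta\cdot\Dbar=1,\qquad\Theta\cdot\delta_{0:\{1,2\}}=-2,$$
and with degree zero on the other components of $Z$.
\end{lemma}

\begin{proof}
Make the base change $e\to P$ of degree two. Then $\lambda$ has degree $22$, and the base points give sections of self-intersection $-2$. The curve $e$ splits into two sections $a,b$ that meet twice and have self-intersection $-3$.

To obtain $\Gamma$, separate $a$ and $b$ by blowing up, and mark $a,b,y_1,\ldots,y_8$. Then $\Gamma\cdot\sum\psi_j=5+5+16$, so $\Gamma\cdot\Dbar=-22+26-6$.

The family marked by $a,y_1,\ldots,y_8$ covers $\Mbar{10,9}$, because $\Dbar$ dominates $\Mbar{10,9}$. To obtain $\Theta$, attach along $y_8$ a rational tail carrying the markings $1$ and $2$. Then $\Theta\cdot\delta_{0:\{1,2\}}=-2$ and $\Theta\cdot\sum\psi_j=3+14$, so $\Theta\cdot\Dbar=-22+17+6$.
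\end{proof}

Now let $R$ be a general pencil in $|H'|$, where $(S',H')\in\F{10}$ is very general. Its members are irreducible and nodal, and such pencils cover $\Kbar$. We have $R\cdot\lambda=11$ and $R\cdot\delta_\irr=78$, hence $R\cdot\Kbar=-1$, cf.\ \cite{FP}.

\begin{lemma}\label{Ksmooth}
The divisor $\Kbar$ is smooth at every point of $R$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the smooth stack of pairs $(S',C)$, with $(S',H')\in\F{10}$ and $C\in|H'|$ stable, and let $c:\mathcal P\to\Mbar{10}$ be the moduli map. The tangent space of $\mathcal P$ is $\mathbb H^1$ of the complex $[T_{S'}\to N_{C/S'}]$. The group $\mathbb H^2$ of this complex vanishes: indeed $H^2(T_{S'})=0$, and $H^1(T_{S'})\to H^1(N_{C/S'})=H^2(\OO_{S'})$ is cup product with $c_1(H')$, which is onto.

The quotient of the complex by $T_{S'}(-C)$ is $R\mathcal{H}om(\Omega_C,\OO_C)$. For every $C\in R$ we therefore have an exact sequence
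$$T_{(S',C)}\mathcal P\xrightarrow{\ dc\ }\mathrm{Ext}^1(\Omega_C,\OO_C)\longrightarrow H^2(S',T_{S'}(-C))\longrightarrow0.$$
The universal curve in $S'\times R$ has ideal sheaf $\OO(-H')\boxtimes\OO_R(-1)$. Hence, in families,
$$\operatorname{coker}(dc)|_R\cong H^2(S',T_{S'}(-H'))\otimes\OO_R(-1).$$
This has rank one, because the image of $c$ is a divisor.

The differential of a local equation of $\Kbar$ kills the image of $dc$, so it defines a map $\operatorname{coker}(dc)|_R\to\OO(\Kbar)|_R$. This map is nonzero, since a general point of $R$ is a smooth point of $\Kbar$. Both sides are line bundles of degree $-1$, so the map vanishes nowhere.
\end{proof}

\section{The minimal model of $\Mbar{10,10}$}\label{minimal}

Let $f:Y\to\overline M$ be a projective resolution of the coarse space of $\Mbar{10,10}$. We represent $K_Y$ by the effective divisor of $\Omega$.

\begin{proposition}\label{numdim}
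We have $\kappa_\sigma(K_Y)=0$.
\end{proposition}

\begin{proof}
Write $f_*P_\sigma(K_Y)$, as a divisor on the stack, in the form
$$M=d\Dbar+k\pi^*\Kbar+\sum a_{i:I}\Delta_{i:I}.$$
The coefficients are non-negative. As $M$ is a limit of movable classes, it has non-negative degree on every covering curve of a prime divisor. We show that $M=0$ in four steps.

First, Lemma \ref{curves} gives $a_{0:\{1,2\}}\geq d\geq2a_{0:\{1,2\}}$. Hence $d=0$, and after permuting the markings $a_{0:I}=0$ for $|I|=2$.

Second, for $|I|\geq3$, move the point of attachment along the rational tail of a general curve in $\Delta_{0:I}$. This covering curve gives
$$-(|I|-2)a_{0:I}+\sum_{j\in I}a_{0:I\setminus\{j\}}\geq0,$$
so all $a_{0:I}$ vanish by induction.

Third, $\pi^{-1}(\Kbar)$ is covered by curves that dominate pencils $R$. They have negative degree on $\pi^*\Kbar$ and miss $\Delta_{i:I}$ for $i\geq1$. Hence $k=0$.

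Finally, let $a=a_{i:I}$ be the largest remaining coefficient. Move the point of attachment along the component of genus $h=10-i\geq5$, which carries $m=10-|I|$ markings. The normal bundle of $\Delta_{i:I}$ has degree $-(2h-2+m)$ on this curve, and the curve meets the rest of the boundary $m$ times. So $-(2h-2+m)a+ma\geq0$, and $a=0$.

Thus $P_\sigma(K_Y)$ is effective and $f$-exceptional. Being a limit of movable classes, it is zero by the negativity lemma \cite[Ch.~III, \S5]{Na}.
\end{proof}

\begin{lemma}\label{exceptional}
The form $\Omega$ vanishes along every $f$-exceptional prime divisor $E$.
\end{lemma}

\begin{proof}
Extend $v=\ord_E$ to the deformation space of the pointed curve $(C,x)$ at a general point of $f(E)$. The inertia group is cyclic of some order $r$, and $v$ takes values in $\frac1r\zz$. If $r=1$, then near a general point of $E$ the map $f$ lifts to the smooth deformation space and contracts $E$, so $v(\Omega)>0$.

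Suppose $r>1$. Let $\sigma\in\mathrm{Aut}(C,x)$ be the generator of inertia that multiplies a uniformizer by $\zeta=e^{2\pi\sqrt{-1}/r}$. Choose coordinates $z_j$ on which $\sigma$ acts by $\zeta^{m_j}$, with $0\leq m_j<r$, and put $\age(\sigma)=\sum m_j/r$. Since $v(z_j)\geq m_j/r$,
\begin{equation}\label{ageineq}
v(\Omega)+1\geq\age(\sigma)+v(Z).
\end{equation}

Forgetting a marking $x_j$ and stabilizing preserves the order of $\sigma$ and does not increase its age. Indeed, the deformation space is the germ of the universal curve at the image of $x_j$, and there are three cases.
\begin{itemize}
\item At a smooth point, the germ has one more coordinate than the base.
\item At a node $t=uw$ whose branches are preserved, $t$ is replaced by $u$ and $w$, and the eigenvalue of $t$ is the product of theirs.
\item At a node whose branches are exchanged, the eigenvalue of $t$ is replaced by its two square roots, and the ages differ by $\frac12$.
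\end{itemize}
If $\sigma$ acts non-trivially on $T_{x_j}C$, we are in the first or third case and the age drops strictly.

Let $\bar\sigma$ be the automorphism induced on the unpointed stable curve. By \cite[Thm.~2]{HM}, either $\age(\bar\sigma)\geq1$, or that curve has an elliptic tail and $r\leq6$. In the second case, (\ref{Z}) gives $v(Z)\geq8/6$, and we conclude by (\ref{ageineq}). In the first case we conclude in the same way if $(C,x)\in Z$.

It remains to treat $\age(\bar\sigma)\ge1$ and $(C,x)\in\UU$. The evaluation map $H^0(\omega_C)\to\bigoplus T^*_{x_j}C$ degenerates along a divisor of $\Mbar{10,10}$. This divisor agrees with $\Dbar$ in the interior and does not contain $\Delta_\irr$, so it misses $\UU$. As $\mathrm{Aut}(C,x)$ acts faithfully on $H^0(\omega_C)$ by \cite[Thm.~1.13]{DM}, the element $\sigma$ acts non-trivially on some $T_{x_j}C$. Therefore $\age(\sigma)>\age(\bar\sigma)\geq1$.
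\end{proof}

\begin{proposition}\label{model}
The variety $Y$ has a $\qq$-factorial terminal minimal model $X$ with $\omega_X\cong\OO_X$, which is isomorphic to $\UU$ in codimension one. In particular $\Cl(X)=\bigoplus_{j=1}^{10}\zz\psi_j$ and $\pi_1(X_\reg)=\pi_1(\UU)$.
\end{proposition}

\begin{proof}
By Proposition \ref{numdim} and Theorem \ref{mmp}, $X$ exists and $Y\dashrightarrow X$ contracts exactly the divisors on which $\Omega$ vanishes. So $\Omega$ trivializes $\omega_X$. By Lemma \ref{exceptional}, the prime divisors of $X$ are those of $\UU$. Curves with automorphisms have codimension at least two in $\UU$. Hence $X_\reg$ and $\UU$ become isomorphic after removing closed subsets of codimension at least two.

Finally, $\Pic(\UU)$ is the quotient of $\Pic(\Mbar{10,10})$ by the components of $Z$. By (\ref{classes}), the relations are $\delta_{i:I}=0$, $\lambda=\sum\psi_j$ and $\delta_\irr=7\lambda$.
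\end{proof}

\section{The smooth locus is simply connected}\label{fundamental}

We use two results of Nori.
\begin{itemize}
\item[(N1)] Let $D$ and $E$ be curves meeting transversally on a smooth projective surface $\hat S$. Assume that $D$ is nodal, with smooth components of positive self-intersection. Then the kernel of $\pi_1(\hat S\setminus(D\cup E))\to\pi_1(\hat S\setminus E)$ is abelian \cite[Prop.~3.27]{No}.
\item[(N2)] Let $A\to B$ be a morphism of smooth varieties with connected general fiber $F$, such that every fiber contains a point where the morphism is smooth. Then $\pi_1(F)\to\pi_1(A)\to\pi_1(B)\to1$ is exact \cite[Lemma~1.5]{No}.
\end{itemize}
Recall also that putting a prime divisor back into its complement in a smooth space divides the fundamental group by the normal closure of a meridian.

\begin{lemma}\label{fiber}
Let $C$ be a general fiber of one of the forgetful maps $\Mbar{10,10}\to\Mbar{10,9}$. Then $\pi_1(C\cap\UU)\to\pi_1(\UU)$ is trivial.
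\end{lemma}

\begin{proof}
By symmetry we may forget the last marking. In the notation of \S\ref{pencils}, we may take the fiber over $(C,a,b,y_1,\ldots,y_7)$ with $C\in P$. Then $C\cap\UU=C\setminus\{a,b,y_1,\ldots,y_{16}\}$. This is a fiber of the map
$$\phi:\Sigma=\tilde S\setminus(C_1\cup C_2\cup e)\longrightarrow P\setminus\{C_1,C_2\}\cong\cc^*.$$

We claim that $\phi$ is an isomorphism on fundamental groups. Blow up twice at each of the two points of tangency with $e$. The proper transforms of $C_1$ and $C_2$ then have self-intersection $14$, and are transversal to each other and to the preimage of $y_0$. The complement of this preimage is $S\setminus\{y_0\}$, which is simply connected. By (N1), $\pi_1(\Sigma)$ is abelian. Thus it is the cokernel of
$$H_2(S,\zz)\to\zz^2,\qquad\gamma\mapsto(\gamma\cdot H,\gamma\cdot H).$$
Since $H$ is primitive in a unimodular lattice, the cokernel is infinite cyclic and generated by a meridian of $C_1$. This proves the claim.

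Let $\Sigma'\to\Sigma$ be the \'etale double cover that orders the two points where a member of $P$ meets $e$. Remove from $\Sigma'$ the finitely many singular points of the fibers, which does not change $\pi_1$. By the claim, $\pi_1(C\cap\UU)\to\pi_1(\Sigma')$ is trivial. It now suffices to check that the moduli map
$$\Sigma'\to\Mbar{10,10},\qquad(y,a',b')\mapsto[C',a',b',y_1,\ldots,y_7,y],\quad\text{where } y\in C'\in P,$$
lands in $\UU$. Its image misses every $\Delta_{i:I}$, since $C'$ is irreducible and the markings are distinct smooth points. It misses $\pi^{-1}(\Kbar)$ by (\ref{disjoint}). Finally, $\omega_{C'}(-a'-b')$ has up to scalars a unique section vanishing at $y_1,\ldots,y_7$, and its zeros are the base points of $P$. This section does not vanish at $y$, so the image misses $\Dbar$ by semicontinuity.
\end{proof}

\begin{proposition}\label{simply}
The stack $\UU$ is simply connected.
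\end{proposition}

\begin{proof}
Set
$$W^+=\Mbar{10}\setminus(\Delta_1\cup\ldots\cup\Delta_5),\qquad W=W^+\setminus\Kbar,\qquad
\UU^+=\pi^{-1}(W)\setminus\bigcup_{|I|\geq3}\Delta_{0:I}.$$
The complement of $\UU$ in $\UU^+$ consists of $\Dbar$ and the $\Delta_{0:I}$ with $|I|=2$. Each of these is met transversally by one of the fibers in Lemma \ref{fiber}, so its meridian is trivial. Hence $\pi_1(\UU)=\pi_1(\UU^+)$.

A general fiber of $\UU^+\to W$ is the complement of the triple diagonals in $C^{10}$. Its fundamental group is $\pi_1(C)^{10}$, and each factor maps trivially to $\pi_1(\UU^+)$ by Lemma \ref{fiber}. Discard the curves with automorphisms, which have codimension at least two in $W$. Then (N2) gives $\pi_1(\UU^+)=\pi_1(W)$.

The stack $W^+$ is simply connected, since the mapping class group is generated by non-separating Dehn twists. So $\pi_1(W)$ is normally generated by a meridian of $\Kbar$. By Lemma \ref{Ksmooth}, $\Kbar$ has a tubular neighborhood along $R$. The unit normal circle bundle, pulled back to $R\cong\pp^1$, therefore maps to $W$, and its fibers map to meridians. Its Euler number is $R\cdot\Kbar=-1$, so its total space is the $3$-sphere. Hence the meridian is trivial.
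\end{proof}

\section{Irreducibility and symmetric quotients}\label{irreducible}

\begin{proof}[Proof of Theorem \ref{thm1}]
Parts (1) and (2) are Propositions \ref{model} and \ref{simply}. By (2) and purity of the branch locus, $X$ has no non-trivial quasi-\'etale cover. It also has no abelian factor. Theorem \ref{BB} thus gives
$$X\cong X_1\times\ldots\times X_k.$$

The $T_{X_i}$ are stable and the $X_i$ have no reflexive $1$-forms. By the K\"unneth formula on the smooth loci, $\mathrm{End}(T_X)=\cc^k$. The kernels of the primitive idempotents are the foliations given by the projections $X\to X_i$. The group $S_{10}$ acts on $\UU$, hence on $X$ by isomorphisms in codimension one, and so it permutes these foliations. A prime divisor is pulled back from $X_i$ exactly when it is tangent to the $i$-th foliation. Therefore $S_{10}$ permutes the corresponding sets of divisors in the same way.

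Each orbit of factors now yields a nonzero invariant effective divisor, pulled back from the product of the factors in that orbit. Divisors coming from different orbits are linearly independent in $\Cl(X)$, as one sees by restricting to general slices. But by (1) the invariant part of $\Cl(X)$ has rank one. So there is a single orbit, all factors have the same dimension, and
$$37=k\cdot\dim X_1.$$
As $\dim X_1\geq2$, we get $k=1$. Since its dimension is odd, $X$ is not symplectic, and hence it is an irreducible Calabi--Yau variety. By \cite[Prop.~F]{GGK}, this is equivalent to the holonomy being $\mathrm{SU}(37)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The group $S_{10}$ acts on the line $H^0(K_Y)=\cc\Omega$. The transposition $(12)$ is a reflection along $\Delta_{0:\{1,2\}}$, where $\Omega$ has a simple zero, so it fixes $\Omega$. Thus $\Omega$ is $S_{10}$-invariant, and by Theorem \ref{barros} it descends to $\F{11,9}$. There it is locally the product of a top form on $\F{11}$ with the nine pullbacks of a relative $2$-form, so it is $S_9$-invariant.

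Let $N$ be a smooth projective model of one of the quotients. We have a generically finite map $X\dashrightarrow N$, and $\Omega$ is the pullback of a holomorphic form $\Omega_N$. By the ramification formula, $0\leq\kappa_\sigma(K_N)\leq\kappa_\sigma(K_Y)=0$. By Theorem \ref{mmp}, $N$ has a terminal model $X'$ on which $\Omega_N$ has no zeros.

A prime divisor $E\subset X$ lies over a divisorial valuation $E'$ of $\cc(X')$, with some ramification index $r$. We have
$$1=\ord_E\Omega+1=r(\ord_{E'}\Omega_N+1).$$
Hence $r=1$ and $\ord_{E'}\Omega_N=0$. As $X'$ is terminal, $E'$ is a divisor on $X'$. Consequently there is an open set $X^\circ\subset X_\reg$, with complement of codimension at least two, that maps to $X'_\reg$.

The image of $\pi_1(X^\circ)=1$ under this dominant morphism has finite index, so $\pi_1(X'_\reg)$ is finite. Moreover the morphism lifts to every connected \'etale cover of $X'_\reg$. The $p$-forms on such a cover therefore inject into $H^0(X^\circ,\Omega^p)$, which is zero for $0<p<37$.
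\end{proof}

\section{The motive of the canonical form}\label{motive}

\subsection{Orthogonal modular forms}
Let $\Lambda=U^2\oplus E_8(-1)^2\oplus\langle-20\rangle$ be the primitive $K3$ lattice of genus $11$. Let $\widetilde{\mathrm O}^+(\Lambda)$ be the group of isometries that act trivially on $\Lambda^\vee/\Lambda$ and preserve a component of the period domain. Ma \cite[Thm.~1.1]{Ma} identifies the canonical forms on a smooth projective model of $\F{11,9}$ with the space $S_{28}(\widetilde{\mathrm O}^+(\Lambda),\det)$ of cusp forms of weight $28$ and character $\det$. The identification is
$$F\mapsto F\,dz\wedge\omega_1\wedge\ldots\wedge\omega_9,$$
where $dz$ is the standard top form on the period domain and $\omega_i$ is the relative $2$-form on the $i$-th factor. By Theorem \ref{thm3} (or by \cite{BM} together with \cite{Ma}),
\begin{equation}\label{dimone}
\dim S_{28}(\widetilde{\mathrm O}^+(\Lambda),\det)=1.
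\end{equation}

Put $\mathbf G=\SO(\Lambda_\qq)$, $K_p=\SO(\Lambda\otimes\zz_p)$ and $K_f=\prod_pK_p$. For every $p$ we have
$$\Lambda\otimes\zz_p\cong U^{10}\oplus\langle-20\rangle,$$
so $\mathbf G$ is split at all finite places. For $p=2,5$, the group $K_p$ acts on the $p$-part of $\Lambda^\vee/\Lambda=\zz/20$ by a sign $\eta_p$.

Let $\eta$ be $\eta_2$ or $\eta_5$. If $\gamma\in\widetilde{\mathrm O}^+(\Lambda)$ has determinant $1$, then $\eta(\gamma)=1$. If it has determinant $-1$, then $-\gamma\in\SO^+(\Lambda)$ and $\eta(-\gamma)=-1$. Since $-1$ acts trivially on forms of even weight,
\begin{equation}\label{inclusion}
S_{28}(\SO^+(\Lambda),\eta)\subset S_{28}(\widetilde{\mathrm O}^+(\Lambda),\det).
\end{equation}
As $\Lambda$ contains $U^2$, strong approximation gives $\mathbf G(\mathbb A)=\mathbf G(\qq)\mathbf G(\rr)^0K_f$. So the left side of (\ref{inclusion}) is also the space of adelic holomorphic cusp forms of weight $28$ on which $K_f$ acts by $\eta$.

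Let $V\subset\mathrm{Sym}^9\Lambda_\qq$ be the representation on harmonic tensors. Its infinitesimal character is
$$(w_1,\ldots,w_{10})=\tfrac12(37,17,15,13,11,9,7,5,3,1).$$
The group $\mathbf G(\rr)=\SO(2,19)$ has ten discrete series $J_1,\ldots,J_{10}$ with this infinitesimal character. The Harish-Chandra parameter of $J_j$ has $\pm w_j$ on the factor $\SO(2)$ of $K^0=\SO(2)\times\SO(19)$. Each $J_j$ restricts to $\mathbf G(\rr)^0$ as a sum of two discrete series. Holomorphic forms of weight $28$ correspond to $J_1$, as $28-\frac{19}2=w_1$.

\subsection{An Arthur parameter}
Let $\Pi_\Upsilon$ be the cuspidal representation of $\GL_4$ obtained by transfer from $\Upsilon$, cf.\ \cite{PSS}. It is everywhere unramified, with infinitesimal character $(\pm\frac{37}2,\pm\frac12)$. Let
$$h=q\prod_{n\geq1}(1-q^n)^4(1-q^{5n})^4$$
be the newform of weight $4$ and level $5$. Let $\Pi_h$ and $\Pi_\Delta$ be the representations of $\mathrm{PGL}_2$ generated by $h$ and $\Delta$. All three representations are of symplectic type, and they are tempered by the theorems of Deligne and Weissauer. Write $[d]$ for the $d$-dimensional irreducible representation of $\mathrm{SL}_2$, and consider the discrete Arthur parameter
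$$\Psi=\Pi_\Upsilon\boxplus\Pi_h\boxplus\Pi_\Delta[7]$$
of $\mathbf G$. It has the infinitesimal character of $V$. Its three summands account for the $w_m$ with $m$ in
$$I_\Upsilon=\{1,10\},\qquad I_h=\{9\},\qquad I_\Delta=\{2,\ldots,8\}.$$
The shape of $\Psi$ is modelled on Ikeda's Miyawaki lifts \cite{I}. See \cite{At} for constructions of such lifts by the multiplicity formula in the Siegel case.

We use Arthur's multiplicity formula as proved by Ta\"ibi \cite{T}, for groups that are quasi-split at all finite places and for regular algebraic infinitesimal character. Let $\mathcal S_\Psi=\{\pm1\}^3/\pm1$, with generators $s_\Upsilon,s_h,s_\Delta$. Each member of a local packet of $\Psi$ carries a character of $\mathcal S_\Psi$. The formula says that the $\Psi$-part of the discrete spectrum is the direct sum of those products $\tau_\infty\otimes\bigotimes_p\tau_p$ of members of the local packets whose characters multiply to Arthur's character $\varepsilon_\Psi$. Here $\varepsilon_\Psi=1$, since the three cuspidal representations have the same type \cite[\S1.5]{A2}. To normalize the characters, we view $\mathbf G$ as a pure inner form of $\SO(U^{10}\oplus\langle-20\rangle)$. It is trivial at every finite place.

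\begin{lemma}\label{mult}
The $\Psi$-part of the discrete spectrum of $\mathbf G$ is $\bigoplus_\tau(J_1\oplus J_{10})\otimes\tau$, where $\tau=\bigotimes_p\tau_p$ runs through the whole finite packet of $\Psi$. It consists of cusp forms.
\end{lemma}

\begin{proof}
At a finite place $p$, the irreducible summands of $\Psi_p$ have dimension $1$ or $7$, apart from a single two-dimensional summand when $p=5$. So there is at most one symplectic summand, and the local component group modulo the center is trivial. Hence each $\tau_p$ carries the trivial character.

The packet at infinity is the Adams--Johnson packet, parametrized as in \cite[\S3]{T}. It has one member for each of the blocks $\{1\}$, $\{2,\ldots,8\}$, $\{9\}$, $\{10\}$. The member for a block $\{j\}$ is $J_j$. For any block, the character of its member is the restriction of Shelstad's character of $J_j$, with $j$ in the block.

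Shelstad's character is a character of $\{\pm1\}^{10}$, read off by comparison with the generic discrete series of the split group $\SO(10,11)$. For the latter all simple roots are non-compact, so $w_m$ belongs to the even orthogonal factor of the maximal compact subgroup exactly when $m$ is even. For $J_j$, it belongs to the even factor exactly when $m=j$. The character is $-1$ on the $m$-th sign precisely when these two assignments differ. For $*\in\{\Upsilon,h,\Delta\}$ we obtain
$$\langle s_*,J_j\rangle=(-1)^{\#\{m\in I_*\,:\,m\text{ even}\}+\#(I_*\cap\{j\})}.$$
The sets $I_\Upsilon$, $I_h$, $I_\Delta$ contain $1$, $0$, $4$ even numbers. So the character is trivial if and only if $j\in\{1,10\}$.

Finally, a discrete automorphic representation that is tempered at infinity is cuspidal \cite{Wa}.
\end{proof}

For a character $\eta$ of $K_f$, write $\tau^\eta$ for the $\eta$-eigenspace of $\tau$.

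\begin{lemma}\label{level}
There are $\eta\in\{\eta_2,\eta_5\}$ and a member $\tau$ of the finite packet of $\Psi$ with $\tau^\eta\neq0$.
\end{lemma}

\begin{proof}
For $p\neq5$ the parameter $\Psi_p$ factors through the dual of the Levi subgroup $\GL_{10}$, and for $p=5$ through that of $\GL_9\times\SO_3$. By \cite[\S2.4]{A2}, the local packet consists of the irreducible summands of a unitary induced representation $\mathrm{Ind}_Q^{\mathbf G(\qq_p)}\xi_p$. For $p\neq5$, the representation $\xi_p$ is unramified. For $p=5$, it is the product of an unramified representation of $\GL_9$ with $\Pi_{h,5}$. We take for $Q$ the stabilizer of the standard maximal isotropic subspace of $U^{10}$, respectively $U^9$.

Let $\chi$ be a character of $K_p$, and suppose that $Q\cap K_p$ acts by $\chi$ on a nonzero vector $u\in\xi_p$. Then the function $qk\mapsto\chi(k)\delta_Q^{1/2}(q)\xi_p(q)u$ on the open set $QK_p$, extended by zero, is a $\chi$-eigenvector in the induced representation. So some member of the packet has such an eigenvector.

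For $p\nmid10$ we take $\chi=1$ and $u$ spherical.

For $p=2$, the group $Q\cap K_2$ maps to $\GL_{10}(\zz_2)$. It acts trivially on the subquotient $\langle-20\rangle$, hence on the discriminant group. With $u$ spherical, both $\chi=1$ and $\chi=\eta_2$ are therefore allowed.

For $p=5$, the group $Q\cap K_5$ maps to $\GL_9(\zz_5)\times\SO(\Lambda')$, where $\Lambda'=(U\oplus\langle-20\rangle)\otimes\zz_5$, and $\eta_5$ factors through the second factor. In $\mathrm{PGL}_2(\qq_5)$, the group $\SO(\Lambda')$ is the normalizer of the Iwahori subgroup, and the kernel of $\eta_5$ is the Iwahori subgroup itself. So $\SO(\Lambda')$ acts on the new vector of $\Pi_{h,5}$ by $\eta_5^b$ for some $b\in\{0,1\}$, and $\chi=\eta_5^b$ is allowed.

Now take $\eta=\eta_2^{1-b}\eta_5^b$.
\end{proof}

Fix this $\eta$. By Lemma \ref{mult}, the lowest weight vector of $J_1$ embeds $\bigoplus_\tau\tau^\eta$ in $S_{28}(\SO^+(\Lambda),\eta)$. Combining Lemma \ref{level} with (\ref{dimone}) and (\ref{inclusion}), we obtain the following.

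\begin{proposition}\label{parameter}
We have $\sum_\tau\dim\tau^\eta=1$, and the cusp form $F$ corresponding to $\Omega$ has Arthur parameter $\Psi$.\qed
\end{proposition}

\subsection{Cohomology}
Let $\Sh$ be the Shimura stack of $\mathbf G$ over $\qq$ of level $\ker\eta_2\cap\ker\eta_5\subset K_f$. Let $\mathbb V$ be the local system attached to $V$, twisted to have weight $18$. Let $IH^*$ be the intersection cohomology of the Baily--Borel compactification with coefficients in $\mathbb V$, defined by taking invariants from a neat level. By Zucker's conjecture, proved by Looijenga and Saper--Stern, $IH^*\otimes\cc$ is given by the $(\mathfrak g,K^0)$-cohomology of the discrete spectrum.

The cohomology of $J_j\otimes V$ is two-dimensional and concentrated in degree $19$. Its Hodge types are $(\frac{37}2\pm w_j,\frac{37}2\mp w_j)$, cf.\ \cite[\S9]{A1}.

The Galois action was computed by Zhu \cite[\S\S9.7--9.8]{Z}, for odd special orthogonal groups that are quasi-split at all finite places. For $\Psi$, whose $\mathrm{SL}_2$-factors all have odd dimension, his result gives the following. Let $\tau$ occur once in the finite packet. Then the multiplicity space of $\tau$ in the virtual module $-\sum(-1)^iIH^i$ is a sum, with coefficients in $\{0,1\}$, of the Galois representations attached to the three summands of $\Psi$. These are normalized so that the eigenvalues of geometric Frobenius are $p^{37/2}$ times the Satake parameters. Their dimensions are $4$, $2$ and $14$, and the first is $\rho_{\Upsilon,\ell}$.

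\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\TT\subset IH^{19}$ be the subspace on which $K_f$ acts by $\eta$ and the Hecke operators prime to $10$ act as prescribed by $\Psi$. The eigenvalues of $\Upsilon$, $h$ and $\Delta$ are rational. So $\TT$ is defined over $\qq$, and its $\ell$-adic realizations are Galois stable.

By Lemma \ref{mult} and Proposition \ref{parameter}, $\TT$ is the multiplicity space of a single $\tau$, and only $J_1$ and $J_{10}$ contribute to it. Thus $\dim\TT=4$. By Zhu's theorem, $\TT\otimes\overline\qq_\ell$ has semisimplification $\rho_{\Upsilon,\ell}$. Cuspidal cohomology injects into ordinary cohomology \cite{Bo}, so $\TT$ is a sub-Hodge structure of $H^{19}(\Sh,\mathbb V)$. It has the four stated types, and $\TT^{37,0}$ is spanned by the class of $F$.

It remains to carry $\TT$ over to $\Mbar{10,10}$. By \cite[\S5]{MP}, the period map from the orientation double cover of $\F{11}$ to $\Sh$ is defined over $\qq$. It identifies the Betti and $\ell$-adic local systems attached to $\Lambda$ with the primitive cohomology of the $K3$ surfaces, twisted to weight zero. Choose a nonempty affine $\qq$-variety $B$ \'etale over this double cover, and let $u:\mathcal Y\to B$ be the ninth fiber power of the universal surface. Then $\mathbb V|_B$ is a summand of $R^{18}u_*\qq$. Since $B$ is affine of dimension $19$, the Leray spectral sequence gives a map
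$$\TT\longrightarrow H^{19}(B,R^{18}u_*\qq)\longrightarrow H^{37}(\mathcal Y,\qq),$$
compatible with Hodge structures and Galois actions. It sends the class of $F$ to that of $F\,dz\wedge\omega_1\wedge\ldots\wedge\omega_9$.

The map of Theorem \ref{barros} is defined over $\qq$, by the uniqueness in its description. So there is a smooth $\qq$-variety $\mathcal Y'$ with \'etale maps to $\mathcal Y$ and to $\Mbar{10,10}$ that agree over $\F{11,9}$. Consider
$$\TT\xrightarrow{\ \alpha\ }H^{37}(\mathcal Y',\qq)\xleftarrow{\ \beta\ }H^{37}(\Mbar{10,10},\qq).$$
After complexification, both images contain the class of the pullback of $\Omega$. This class is nonzero, because holomorphic forms on a smooth projective variety inject into the cohomology of any dense Zariski open subset.

For all large $\ell$ the representation $\rho_{\Upsilon,\ell}$ is irreducible \cite[Thm.~B]{R}. The rational subspaces $\ker\alpha\neq\TT$ and $\alpha^{-1}(\operatorname{im}\beta)\neq0$ have Galois stable $\ell$-adic realizations. Hence $\alpha$ is injective and $\operatorname{im}\alpha\subset\operatorname{im}\beta$.

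An ample class defined over $\qq$ gives a Galois equivariant polarization of $H^{37}(\Mbar{10,10},\qq)$. The orthogonal complement of $\ker\beta$ in $\beta^{-1}(\operatorname{im}\alpha)$ is then a direct summand isomorphic to $\TT$, both as a Hodge structure and as a Galois module. It contains $H^{37,0}$, since $h^{37,0}=1$.
\end{proof}

\section{Further applications}\label{further}

\subsection{Holomorphic tensors on $\Mbar{10,10}$}
The result of \cite{BM} concerns powers of the canonical bundle. Theorem \ref{thm1} determines all covariant holomorphic tensors.

\begin{corollary}
Let $Y$ be a smooth projective model of $\Mbar{10,10}$. For every $m\geq0$,
$$H^0\big(Y,(\Omega^1_Y)^{\otimes m}\big)\cong\big((\cc^{37})^{\otimes m}\big)^{\mathrm{SL}_{37}}.$$
In particular, $H^{p,0}(\Mbar{10,10})=0$ for $0<p<37$, and $Y$ has no nonzero symmetric differentials of positive degree.
\end{corollary}

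\begin{proof}
Tensors on $Y$ give tensors on $X_\reg$. By the Bochner principle \cite[Thm.~A]{GGK}, the latter are the invariants of the holonomy group $\mathrm{SU}(37)$. These vanish unless $m=37k$, and are then spanned by permutations of $\Omega^{\otimes k}$. Such tensors are holomorphic on $Y$.
\end{proof}

\subsection{The $L$-function of a Borcherds product}
Ma \cite[Thm.~1.3]{Ma} obtains a nonzero element of $S_{28}(\widetilde{\mathrm O}^+(\Lambda),\det)$ as a quasi-pullback of the Borcherds form $\Phi_{12}$. By (\ref{dimone}) it is a multiple of $F$, so Proposition \ref{parameter} gives the following.

\begin{corollary}\label{borcherds}
This Borcherds product is a Hecke eigenform at all primes $p\neq2,5$. Away from $2$ and $5$, its standard $L$-function is
$$L(s,\Pi_\Upsilon)\,L(s,\Pi_h)\prod_{i=-3}^{3}L(s+i,\Pi_\Delta).$$
\end{corollary}

\end{document}
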